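\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\aut}{\G^{aut}(M_N(\C),\psi)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{deff}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{notaz}{Notation}
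\newtheorem{remark}{Remark}

\begin{document}

\begin{center}
{\LARGE\bf Free Araki--Woods factors from free unitary quantum groups and free wreath products}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent Let $U_Q^+$ be the free unitary quantum group of a positive matrix $Q\in GL_N(\C)$ with $\Tr(Q)=\Tr(Q^{-1})$. We prove that, for every $N\geq 2$ and every $Q$ outside a compact set, $L^\infty(U_Q^+)$ is a free Araki--Woods factor and the Haar state is a free quasi-free state. In the same range, we show that the von Neumann algebra of the quantum automorphism group $\aut$ is freely complemented in a free Araki--Woods factor. As a consequence, $L^\infty(\G\wr_*\aut)$ is a free Araki--Woods factor, independent of $\G$, whenever $\G$ is an infinite compact metrizable group or the dual of a free group.
\end{abstract}

\section*{Introduction}

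The free unitary quantum groups $U_Q^+$ of Van Daele and Wang \cite{vdw96} are the universal objects among Woronowicz's compact matrix quantum groups \cite{wor87}. Their duals are the quantum counterparts of the free groups, and one would like to know whether the analogy goes as far as an isomorphism of von Neumann algebras. In \cite{ban97}, Banica proved that $L^\infty(U_2^+)\cong L(\mathbb F_2)$. When $Q\neq 1$ the Haar state is not a trace, and the natural candidates are Shlyakhtenko's free Araki--Woods factors \cite{shl97}. The almost periodic ones of type III are classified by a non-trivial countable subgroup $\Lambda\subset\R_+^*$, and we denote them by $(T_\Lambda,\varphi_\Lambda)$. De Commer, Freslon and Yamashita \cite{dcfy14} showed that $L^\infty(U_Q^+)$ is indeed a free Araki--Woods factor when $Q$ has size $N=2$. Both results rely on the amenability of the duals of the groups $SU_q(2)$.

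For $N\geq 3$ there is a good deal of indirect evidence. The algebra $L^\infty(U_Q^+)$ is a full factor with the complete metric approximation property \cite{dcfy14}. The generators of the free orthogonal quantum groups approach generalized circular elements in distribution when the quantum dimension grows \cite{bk16}. Such evidence can mislead, since $L^\infty(O_N^+)$ has the corresponding properties and is not a free group factor \cite{bv18}. To our knowledge, $L^\infty(U_Q^+)$ has not been identified for any matrix of size $N\geq 3$.

The same question arises for the quantum automorphism groups \cite{wan98} and for the free wreath products. The latter were defined by Bichon \cite{bic04} for $S_n^+$, and by Fima and Pittau \cite{fp16} for an arbitrary $\G^{aut}(B,\psi)$. In \cite{fp16} the representation category is computed, and approximation properties are deduced by monoidal equivalence. A monoidal equivalence, however, does not determine the isomorphism class of the von Neumann algebra.

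In this paper we answer the question for $U_Q^+$, and for a family of free wreath products, when the quantum dimension is large. Let $q_1,\dots,q_N$ be the eigenvalues of $Q$, normalized so that $\Tr(Q)=\Tr(Q^{-1})=\delta$. Let $\Lambda$ be the group generated by the products $q_iq_j$, let $\Lambda_0$ be the group generated by the ratios $q_i/q_j$, and put $\psi=\delta^{-1}\Tr(Q\,\cdot\,)$. We prove that there is a constant $\delta_N$ such that, whenever $\delta\geq\delta_N$,
$$(L^\infty(U_Q^+),h)\cong (T_\Lambda,\varphi_\Lambda),$$
$$L^\infty(\aut)*L(\Z)\cong T_{\Lambda_0},\qquad L^\infty(\G\wr_*\aut)\cong T_{\Lambda_0}.$$
Here $\G$ is any infinite compact metrizable group or the dual of any non-trivial countable free group. For each $N$, the matrices left out form a relatively compact set. We do not estimate $\delta_N$, and the case of small $\delta$, which includes the Kac case, remains open.

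Distributions close to a free Gaussian one are usually treated by free transport \cite{gs14,nel15,dgs21}. Those theorems do not apply to the generators of $U_Q^+$, which satisfy polynomial relations. We use instead the modular structure as a direction of time. After taking a crossed product, the columns of the fundamental matrix are indexed by the edges of an infinite weighted graph, of the kind considered in \cite{dcy15}. We construct them one at a time from free Gaussian noise, in such a way that each step can be reversed and the remote past is forgotten. This is a free version of coupling from the past \cite{pw96}. The time reversal of free diffusions was studied by Dabrowski \cite{dab14}; in our case the quantum symmetry reduces it to the computation of two scalars. The recent isomorphism theorems for free group factors \cite{oai26,shl26} are not used.

After the preliminaries of section 1, we introduce in section 2 the partial families of columns, which we call frames. In section 3 we add one column to a frame by means of a free diffusion. The last column at a vertex needs a different construction, given in section 4. These two steps are iterated in section 5, and the isomorphisms above are proved in section 6.

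\section{Preliminary results}

\begin{notaz}
Von Neumann algebras have separable predual. States and conditional expectations are normal and faithful, and free products are reduced. We write $E_B$ for the expectation onto $B$ and $\mathrm e_{ab}$ for matrix units. An \emph{eigenoperator} of $(A,\varphi)$ with \emph{eigenvalue} $\lambda$ is an element $x$ such that $\sigma_t^\varphi(x)=\lambda^{it}x$. It satisfies $\varphi(xy)=\lambda\varphi(yx)$. The centralizer is denoted by $A^\varphi$. The letter $C$ stands for constants which depend only on $N$.
\end{notaz}

Fix $N\geq2$ and $Q=\mathrm{diag}(q_1,\dots,q_N)>0$ with $\Tr(Q)=\Tr(Q^{-1})=\delta$. The quantum group $G=U_Q^+$ is defined by the unitarity of the matrices $u=(u_{ij})$ and $v=((q_i/q_j)^{1/2}u_{ij}^*)$. The pairs $(u,Q)$ and $(v,Q^{-1})$ play symmetric roles. We put $M=L^\infty(G)$. For the Haar state $h$, the element $u_{ij}$ has eigenvalue $q_iq_j$.

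We recall the results of \cite{ban97}. The intertwiners between tensor products of copies of $u$ and $v$ are spanned by the noncrossing pairings built from identities and from the duality morphisms between $u$ and $v$. The irreducible representations are indexed by the words in $u,v$. The tensor product of a letter with a word $\kappa$ is the sum of their concatenation $\kappa^+$ and possibly of the word $\kappa$ with its first letter deleted. It follows that
\begin{equation}\label{growth}
\dim_q(\kappa^+)\geq(\delta-1)\dim_q(\kappa).
\end{equation}

Let $\cL\subset M\ot M_2(\C)$ be the von Neumann algebra generated by the elements $u_{ij}\ot\mathrm e_{01}$. It contains the diagonal $\C^2=\C1_0\oplus\C1_1$. Its corner $M_0=1_0\cL1_0$ is generated by the $u_{ij}u_{kl}^*$, and is equal to $L^\infty(\aut)$ with $\psi=\delta^{-1}\Tr(Q\,\cdot\,)$ \cite{ban97,ban02}. The corner $M_1=1_1\cL1_1$ is the analogous algebra for $Q^{-1}$. In the terminology of \cite{fp16}, $\psi$ is a $\delta^2$-form, and every faithful state on $M_N(\C)$ is conjugate to such a state.

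\begin{remark}\label{diffuse}
The centralizers $M_0^h$ and $M_1^h$ are diffuse. Indeed, $M_i$ has no finite dimensional summand, because the character of $u\ot v$ or $v\ot u$ has the free Poisson law of parameter $1$. By \cite[Section 6]{ks24}, the von Neumann algebra of a compact quantum group never has an infinite type I factor as a direct summand. So $M_i$ is diffuse. Finally, an almost periodic state with trivial centralizer only exists on $\C$, so a minimal projection of $M_i^h$ would be minimal in $M_i$.
\end{remark}

Let $D$ be an atomic abelian algebra, and write $E$ for the expectations onto $D$. We call \emph{Gaussian family} a family $(c_k)$ of non-zero elements, each supported between two minimal projections of $D$, with the following properties. The real and imaginary parts form a $D$-valued semicircular system \cite{shl99}. The only non-zero covariances are those between $c_k$ and $c_k^*$. Some of the $c_k$ may be self-adjoint. To \emph{adjoin} the family to $A\supset D$ means to form $A*_DW^*(D,c_k)$. The linear combinations of the elements $xc_ky$ and $xc_k^*y$, with $x,y\in A$, then form an $A$-valued semicircular system. So, to see that a family of such combinations is Gaussian and free from $A$, it is enough to compute its $A$-valued covariances. Each such combination $X$ satisfies
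\begin{equation}\label{khin}
\|X\|\leq\|E_A(X^*X)\|^{1/2}+\|E_A(XX^*)\|^{1/2}.
\end{equation}

When $D=\C$, a countable Gaussian family whose eigenvalues generate a group $\Lambda\neq\{1\}$ generates $(T_\Lambda,\varphi_\Lambda)$ \cite{shl97}. This is a type III factor, its centralizer is a II$_1$ factor, and $T_\Lambda*T_\Lambda\cong T_\Lambda*L(\mathbb F_n)\cong T_\Lambda$ in a state preserving way, for $1\leq n\leq\infty$.

We need two more standard facts. First, the relative commutant in $A_1*A_2$ of a diffuse subalgebra of the centralizer of $A_1$ is contained in $A_1$ \cite[Proposition 3.1]{ued11}. Second, suppose that $A^\varphi$ is a II$_1$ factor and that $\lambda$ is an eigenvalue. Then two projections $p,p'\in A^\varphi$ with $\varphi(p')=\lambda\varphi(p)$ are the source and range of a partial isometry of eigenvalue $\lambda$. The next two lemmas are compression arguments of a familiar kind (compare \cite{shl97,hn20}).

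\begin{lemma}\label{centr}
Let $(A,\varphi)$ be almost periodic and let $p\in A^\varphi$ be a projection with central support $1$ in $A$. Suppose that $pA^\varphi p$ is a II$_1$ factor and that every eigenvalue of $A$ occurs in $pAp$. Then $A^\varphi$ is a II$_1$ factor.
\end{lemma}

\begin{proof}
Let $f\in A^\varphi$ be a non-zero projection. Choose non-zero eigenoperators $x\in pAf$ and $y\in pAp$ with inverse eigenvalues. Since $pA^\varphi p$ is a factor, it contains some $z$ with $yzx\neq0$. Thus $pA^\varphi f\neq0$, and $p$ has central support $1$ in $A^\varphi$.
\end{proof}

\begin{lemma}\label{gauss}
Let $(A,\varphi)$ be almost periodic with group of eigenvalues $\Lambda\neq\{1\}$, and suppose that $A^\varphi$ is a II$_1$ factor. Let $A'$ be obtained by adjoining, over a finite dimensional abelian subalgebra of $A^\varphi$, a non-empty countable Gaussian family with eigenvalues in $\Lambda$. Then $pA'p\cong pAp*T_\Lambda$ in a state preserving way, for every non-zero projection $p\in A^\varphi$.
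\end{lemma}

\begin{proof}
Every positive number is the sum of an infinite sequence in $\Lambda$ whose ratios generate $\Lambda$. Hence every non-zero projection of $A^\varphi$ can be written $\sum_kv_kv_k^*$, where $v_k^*v_k=p$ and the $v_k$ are eigenoperators whose eigenvalues form such a sequence. For a member $c$ of the family, let $(v_k)$ and $(w_l)$ be the partial isometries attached to its two supporting projections. We have $\varphi(v_kyv_{k'}^*)=\delta_{kk'}\lambda_k\varphi(y)$ for $y\in pAp$, and similarly for the $w_l$. So the elements $v_k^*cw_l$, with $k\leq l$ when $c=c^*$, form a Gaussian family over $\C p$ which is free from $pAp$. They generate $T_\Lambda$, and together with $pAp$ they generate $pA'p$.
\end{proof}

\section{Frames}

Let $(\epsilon_j)$ be the basis of $\Z^N$ and put $|a|=\sum_ja_j$. We consider the bipartite graph with vertex set $V=\{a\in\Z^N:|a|\in\{0,1\}\}$, in which an even vertex $a$ is joined to each $a+\epsilon_j$. Edges are oriented, and an edge $e$ has a source $s(e)$, a target $t(e)$ and a reverse $\bar e$. Put $w_a=\prod_jq_j^{a_j}$ and $\mu(e)=w_{t(e)}/w_{s(e)}$. Then $\sum_{s(e)=a}\mu(e)=\delta$ for every $a$. We set $(u_a,Q_a)=(u,Q)$ if $a$ is even and $(u_a,Q_a)=(v,Q^{-1})$ if $a$ is odd.

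From now on $D=\ell^\infty(V)$, with minimal projections $p_a$. Until the end of section 5, freeness is understood over $D$ unless otherwise stated.

\begin{deff}
A \emph{$G$-space} is a von Neumann algebra $A\supset D$, with an expectation $E:A\to D$ and an action $\alpha:A\to M\ot A$ which fixes $D$ and preserves $E$. We require that the modular group of the weight $\phi=\sum_aw_aE(\cdot)_a$ satisfy $\alpha\circ\sigma_t^\phi=(\vartheta_t\ot\id)\circ\alpha$, where $\vartheta_t$ is the automorphism $u\mapsto Q^{it}u$ of $M$.
\end{deff}

An invariant subalgebra containing $D$ is preserved by $\sigma^\phi$, so it is the range of an equivariant expectation. Amalgamated free products of $G$-spaces over such subalgebras are again $G$-spaces.

If $\kappa$ is a unitary representation of $G$, a \emph{$\kappa$-column} is a column $x=(x_i)$ over $A$ such that $\alpha(x_i)=\sum_k\kappa_{ik}\ot x_k$. Let $e$ be an edge from $a$ to $b$. A \emph{column of type $e$} is a $u_a$-column $\xi$ with entries in $p_aAp_b$. Its entry $\xi_i$ has eigenvalue $(Q_a)_{ii}$, and
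$$\xi^\flat=\mu(e)^{-1/2}\big((Q_a)_{ii}^{1/2}\xi_i^*\big)_i$$
is a column of type $\bar e$, with $\xi^{\flat\flat}=\xi$. For two columns of type $e$, the element $\xi^*\zeta=\sum_i\xi_i^*\zeta_i$ is invariant. We define a scalar product, with norm $\|\cdot\|_2$, by $E(\xi^*\zeta)=\langle\xi,\zeta\rangle p_b$.

A \emph{covariant matrix} at $a$ is an element $Y\in M_N(p_aAp_a)$ such that $\alpha(Y)=u_aYu_a^*$. Its expectation is a scalar matrix, which we write $\delta^{-1}\tr(Y)p_a$. By the modular condition, $\tr$ is a trace on the covariant matrices and
\begin{equation}\label{kms}
\tr(\zeta\xi^*)=\mu(e)\langle\xi,\zeta\rangle,\qquad\|\xi^\flat\|_2=\|\xi\|_2.
\end{equation}

\begin{deff}
Let $I$ be a set of edges stable under reversal. A \emph{frame} on $I$ is a family $\xi_I=(\xi_e)_{e\in I}$, where $\xi_e$ is a column of type $e$, such that $\xi_{\bar e}=\xi_e^\flat$ and
\begin{equation}\label{rel}
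\xi_e^*\xi_f=\delta_{ef}\,p_{t(e)}\qquad\text{whenever }s(e)=s(f).
\end{equation}
We write $W^*(\xi_I)$ for the algebra generated by $D$ and the entries. We denote by $I_a$ the set of edges of $I$ with source $a$.
\end{deff}

Let $\cA\supset\C^2$ be graded by $\Z^N$. We denote by $\widehat\cA$ the von Neumann algebra spanned by the elements $x\ot\mathrm e_{ab}$, where $a,b\in V$ and $x\in1_{|a|}\cA1_{|b|}$ has degree $b-a$. With $\deg u_{ij}=\epsilon_j$, the comultiplication makes $\widehat\cL$ a $G$-space. The columns $(u_{ij}\ot\mathrm e_{a,a+\epsilon_j})_i$ and their images under $\flat$ form a frame on all the edges, the \emph{canonical frame}.

\begin{lemma}\label{rigid}
Let $\xi_I$ be a frame and $B=W^*(\xi_I)$.
\begin{enumerate}
\item The frame has the same $D$-valued distribution as the restriction to $I$ of the canonical frame.
\item The invariant elements of $p_aBp_a$ are scalars. For $e\in I$, the columns of type $e$ over $B$ are the multiples of $\xi_e$.
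\item The covariant matrices at $a$ over $B$ are spanned by the identity and the $\xi_f\xi_f^*$, $f\in I_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The monomials in the entries of the frame are multiples of entries of the columns $\zeta=\xi_{e_1}\ot\dots\ot\xi_{e_n}$, where $e_1,\dots,e_n$ is a path. By averaging over $G$, the spaces in (2) and (3) are spanned by elements $T\zeta$, where $T$ is an intertwiner with target $1$, $u_a$ or $u_a\ot\overline{u_a}$. A duality morphism applied to two consecutive factors gives a multiple of $\xi_{\bar e_k}^*\xi_{e_{k+1}}$, which is evaluated by \eqref{rel}. So only the through strings of $T$ and a possible cup remain. Since the graph has no multiple edges, this gives (2) and (3). Moreover $E(\zeta)$ is a fixed vector. It is therefore determined by the elements $T\zeta$ with $T$ of target $1$, which gives (1).
\end{proof}

A \emph{circular column} of type $e$ is a column $c$ whose entries form a Gaussian family with
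$$E(c_ic_i^*)=\delta^{-1}\mu(e)\,p_a,\qquad E(c_i^*c_i)=\delta^{-1}(Q_a)_{ii}^{-1}\,p_b.$$
These are the covariances of the canonical column, so they are $G$-invariant. By the Wick formula, adjoining $c$ to a $G$-space $A$ gives a $G$-space. Let $\cK(A)$ be the $\|\cdot\|_2$-completion of the space of columns of type $e$ whose entries are sums of terms $xc_ky$ and $xc_k^*y$, with $x,y$ eigenoperators of $A$.

We also have to control operator norms. Let $A_0$ be the span of the eigenoperators, and let $\rho(x)$ be the right multiplication by $x\in A_0$ on $H=L^2(A,\phi)$. Let $\cB$ be the Banach algebra obtained by completing $A_0\odot A_0^{op}$ for the norm
$$\Big\|\sum x_k\ot y_k\Big\|_\cB=\max\Big(\Big\|\sum\rho(x_k)\ot y_k\Big\|,\ \Big\|\sum\rho(y_k^*)\ot x_k^*\Big\|\Big).$$
Let $X=p_a(\sum x_kgy_k)p_b$, where $g$ is an entry of $c$ or its adjoint. For $\omega\in H$, the number $\langle\omega,E_A(X^*X)\omega\rangle$ is at most a fixed multiple of $\|(\sum\rho(x_k)\ot y_k)(p_a\ot p_b\omega)\|^2$. The same argument applies to $X^*$. By \eqref{khin}, the map $\sum x_k\ot y_k\mapsto X$ is therefore bounded from $\cB$ to the operator norm.

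Now let $\xi_I$ be a frame in $A$, and let $e\in I$ go from $a$ to $b$. Put $P_a=\sum_{f\in I_a}\xi_f\xi_f^*$ and $R_a=\sum_{f\in I_a}\mu(f)$. By \eqref{rel} for the reversed edges,
\begin{equation}\label{ptr}
\sum_i(Q_a)_{ii}(P_a)_{ii}=R_a\,p_a.
\end{equation}
The maps $\sP\zeta=P_a\zeta$ and $\sP'\zeta=(P_b\zeta^\flat)^\flat$ are given by elements of $M_N(\cB)$. They are orthogonal projections on $\cK(A)$. The next proposition bounds their angle. It is a Haagerup inequality in degree one, in the spirit of \cite{ver07}.

\begin{prop}\label{angle}
Let $\theta=(\sqrt{R_a}+\sqrt{R_b})/\sqrt{\delta-1}$. Then $\|(\sP'\sP\sP')^n\|_{M_N(\cB)}=O(\theta^{2n})$, and $\sP'\sP\sP'$ has norm at most $\theta^2$ on $\cK(A)$.
\end{prop}

\begin{proof}
The first assertion gives $\|(\sP'\sP\sP')^n\zeta\|_2=O(\theta^{2n})$ for a dense set of $\zeta$. This implies the second one, because $\sP'\sP\sP'$ is self-adjoint on $\cK(A)$. The two norms defining $\cB$ are exchanged by $\flat$, so we only treat the first. By symmetry we may take $a$ even.

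Put $\xi=\sum_{f\in I_a}\xi_f$ and $\eta=\sum_{f\in I_b}\xi_f$. The targets of the edges at a vertex are distinct, so these are partial isometries with ranges $P_a$ and $P_b$. Put also $\bar\xi=(q_i^{1/2}\xi_i^*)_i$ and $\bar\eta=(q_i^{-1/2}\eta_i^*)_i$. By \eqref{ptr}, $\|\bar\xi\|^2=R_a$ and $\|\bar\eta\|^2=R_b$.

We have $\sP_{ik}=(P_a)_{ik}\ot1$ and $\sP'_{ik}=(q_k/q_i)^{1/2}\,1\ot(P_b)_{ki}$. Apply $x\ot y\mapsto\rho(x)\ot y$ to the entries, transpose, and conjugate by $Q^{-1/2}$. This anti-homomorphism sends $\sP'$ to $1\ot\eta\eta^*$. It sends $\sP$ to $WW^*\ot1$, where $W$ is the partial isometry with entries $W_k=\rho(q_k^{-1/2}\xi_k^*)$ and $W_k^*=\rho(q_k^{1/2}\xi_k)$. So it is enough to prove that $m=\sum_kW_k^*\ot\eta_k$ has norm at most $\theta$ on $H\ot H$.

For two $\kappa$-columns $x,y$ with square integrable entries, put $[x,y]=\sum_kx_k^*\ot y_k$. If $\kappa$ is irreducible, invariance and the modular condition give $\phi(x_kx_l'^*)=\delta_{kl}\,\phi(x'^*x)/\dim_q(\kappa)$. Hence
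\begin{equation}\label{cot}
\langle[x,y],[x',y']\rangle=\frac{\phi(x'^*x)\,\phi(y^*y')}{\dim_q(\kappa)}.
\end{equation}
Let $H_\kappa$ be the closed span of these vectors. The spaces $H_\kappa$ are mutually orthogonal, and
$$m[x,y]=[\bar\xi\ot x,\eta\ot y],\qquad m^*[x,y]=[\xi\ot x,\bar\eta\ot y].$$
So $\bigoplus_\kappa H_\kappa$ reduces $m$. It contains the separating family of vectors $p_{a'}\ot p_{b'}$, so $\|m\|$ can be computed on it. There $m=m_++m_-$, where $m_\pm$ changes the length of $\kappa$ by $\pm1$.

By \eqref{cot}, the restriction $m_+:H_\kappa\to H_{\kappa^+}$ is $(\dim_q\kappa/\dim_q\kappa^+)^{1/2}$ times the tensor product of two operators of norms at most $\|\bar\xi\|$ and $\|\eta\|$. The map $\kappa\mapsto\kappa^+$ is injective, so \eqref{growth} gives $\|m_+\|^2\leq R_a/(\delta-1)$. The same argument for $m^*$ gives $\|m_-\|^2\leq R_b/(\delta-1)$.
\end{proof}

\section{A diffusion on the extensions of a frame}

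In this section and the next, $\xi_I$ is a frame, $B=W^*(\xi_I)$, and $e\notin I$ is an edge from $a$ to $b$ of weight $\mu=\mu(e)$. An \emph{extension} is a column $\xi$ of type $e$ which, together with $\xi^\flat$, extends the frame. By Lemma \ref{rigid}, extensions exist in a $G$-space containing $B$.

When two frames $\xi_I,\tilde\xi_I$ are given in the same $G$-space, we put $d_f=\|\xi_f-\tilde\xi_f\|_2=d_{\bar f}$ and
\begin{equation}\label{eps}
\varepsilon_e=\sum_{f\in I_a}\Big(\frac{\mu(f)}\delta\Big)^{1/2}d_f+\delta^{-1/2}\max_{f\in I_a\cup I_b}d_f.
\end{equation}

In this section the symbols $P_a,R_a,\sP,\sP'$ refer to the extended frame. We assume that $\delta$ is large in terms of $N$ and that
\begin{equation}\label{room}
\delta-R_a\geq\max(\mu,\delta/N),\qquad R_b\leq N.
\end{equation}
Then $\theta^2\leq1-\frac1{2N}$ in Proposition \ref{angle}.

A \emph{Brownian column} is a family $(S(t))_{t\leq0}$ of columns of type $e$, with $S(0)=0$, whose increments over disjoint intervals are free. The increment over an interval of length $\tau$ is $\sqrt\tau$ times a circular column.

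\begin{prop}\label{step1}
Let $S$ be a Brownian column free from $B$. There are an extension $\xi_e$ and a Brownian column $S'$, free from $W^*(B,\xi_e)$, such that
$$W^*(B,S)=W^*(B,\xi_e,S').$$
They are canonical functions of $S$ and of the $\xi_f$, $f\in I_a\cup I_b$. If $S$ is free from $W^*(\xi_I,\tilde\xi_I)$, then $\|\xi_e-\tilde\xi_e\|_2\leq C\varepsilon_e$ and $\|S'(t)-\tilde S'(t)\|_2\leq C|t|\varepsilon_e$.
\end{prop}

We first define a random tangent vector to the set of extensions. Let $\xi$ be an extension in a $G$-space $A$, and let $c$ be a circular column free from $A$. Put
\begin{equation}\label{sigma}
\varsigma_0=(1-P_a)c+\tfrac12\xi(\xi^*c-c^*\xi),\qquad\omega=(1-\sP'\sP\sP')^{-1}\sP'\varsigma_0,\qquad\varsigma=\varsigma_\xi(c)=\varsigma_0-(1-\sP)\omega.
\end{equation}
We have $\sP'\omega=\omega$, so $\sP'\varsigma=0$, and $\sP\varsigma=\sP\varsigma_0$. Therefore
\begin{equation}\label{tangent}
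\xi_f^*\varsigma=0\ \ (f\in I_a),\qquad\xi^*\varsigma+\varsigma^*\xi=0,\qquad P_b\varsigma^\flat=0.
\end{equation}
By Lemma \ref{rigid}, the numbers $\beta=\|\varsigma\|_2^2$ and $\gamma=\langle\varsigma,c\rangle$ do not depend on the frame or on the extension, and
\begin{equation}\label{ito}
E_A(\varsigma^*\varsigma)=\beta p_b,\qquad E_A(\varsigma^{\flat*}\varsigma^\flat)=\beta p_a.
\end{equation}

\begin{lemma}\label{lip}
Let $\xi,\tilde\xi$ be extensions of two frames in $A$, and let $d_e=\|\xi-\tilde\xi\|_2$. Then
$$\|\varsigma-\tilde\varsigma\|_2^2\leq\Big(\beta-\frac1{4N}\Big)d_e^2+C\varepsilon_e^2.$$
\end{lemma}

\begin{proof}
Let $Y$ be a covariant matrix and let $x,y,x',y'$ be columns of type $e$ over $A$. Then
$$\|Yc\|_2^2=\delta^{-1}\tr(Y^*Y),\qquad\langle xc^*y,x'c^*y'\rangle=\frac\mu\delta\langle x,x'\rangle\langle y,y'\rangle,\qquad\langle Yc,xc^*y\rangle=0.$$
By \eqref{room}, it follows that
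$$\|\varsigma_0\|_2^2=\frac{\delta-R_a+\mu/2}\delta\geq\frac\mu\delta+\frac1{2N}.$$
Write $\varsigma_0=c-\sum_{f\in I_a}\xi_f\xi_f^*c-\frac12(\xi\xi^*c+\xi c^*\xi)$ and put $z=\langle\xi,\tilde\xi\rangle$. We have $\tr(\xi\xi^*\tilde\xi\tilde\xi^*)\geq\mu|z|^2$. So the last terms of $\varsigma_0$ and $\tilde\varsigma_0$ differ by a column of squared norm at most
$$\frac\mu{4\delta}\big(2-2|z|^2+2-2\,\mathrm{Re}(z^2)\big)=\frac\mu\delta\big(1-(\mathrm{Re}\,z)^2\big)\leq\frac\mu\delta\,d_e^2.$$
Thus $\|\varsigma_0-\tilde\varsigma_0\|_2\leq(\mu/\delta)^{1/2}d_e+2\varepsilon_e$. Let $d$ be the maximum of the $d_f$ for $f\in I_a\cup I_b\cup\{e\}$. Since $\delta$ is large, the lemma follows from the two estimates
\begin{equation}\label{small}
\|\omega\|_2\leq C\delta^{-1/2},\qquad\|(1-\sP)\omega-(1-\tilde\sP)\tilde\omega\|_2\leq C\delta^{-1/2}d,
\end{equation}
which we now prove.

If $\zeta=Yc$ or $\zeta=xc^*y$, the matrix $E_A(\zeta^\flat\zeta^{\flat*})$ has the form $1_N\ot g$ with $g\in A$. Then \eqref{kms} and \eqref{ptr} give $\|\sP'\zeta\|_2^2=\delta^{-1}R_b\|\zeta\|_2^2$, and the same holds for $\tilde\sP'$. Hence
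\begin{equation}\label{small2}
\|\sP'\varsigma_0\|_2\leq C\delta^{-1/2},\qquad\|\tilde\sP'(\varsigma_0-\tilde\varsigma_0)\|_2\leq C\delta^{-1/2}d.
\end{equation}
Since $\|(1-\sP'\sP\sP')^{-1}\|\leq2N$, this gives the first half of \eqref{small}.

Next, let $\zeta\in\cK(W^*(B,\xi))$. By Lemma \ref{rigid}, $E_A(\zeta\zeta^*)=\sum_ft_f\xi_f\xi_f^*+t(1-P_a)$, with $t,t_f\geq0$ and $f\in I_a\cup\{e\}$. For a covariant matrix $Y$ over $A$, \eqref{kms} gives
$$\mu\|Y\zeta\|_2^2=\sum_ft_f\,\mu(f)\|Y\xi_f\|_2^2+t\,\tr\big(Y^*Y(1-P_a)\big).$$
In particular $\sum_ft_f\mu(f)=\mu\|\sP\zeta\|_2^2$ and $t(\delta-R_a)\leq\mu\|\zeta\|_2^2$. For $Y=P_a-\tilde P_a$ we have $Y\xi_f=(1-\tilde P_a)(\xi_f-\tilde\xi_f)$ and $\tr(Y^*Y)\leq CR_ad^2$. Therefore
$$\|(\sP-\tilde\sP)\zeta\|_2^2\leq d^2\Big(\|\sP\zeta\|_2^2+\frac{CR_a}{\delta-R_a}\|\zeta\|_2^2\Big).$$
The same inequality holds for $\sP'$, with $R_b$ in place of $R_a$. By \eqref{room}, both $\sP-\tilde\sP$ and $\sP'-\tilde\sP'$ have norm at most $Cd$ on $\cK(W^*(B,\xi))$. Using \eqref{small2}, we also get $\|(\sP'-\tilde\sP')\varsigma_0\|_2\leq C\delta^{-1/2}d$. Finally,
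$$(1-\tilde\sP'\tilde\sP\tilde\sP')(\omega-\tilde\omega)=(\sP'\sP\sP'-\tilde\sP'\tilde\sP\tilde\sP')\omega+(\sP'-\tilde\sP')\varsigma_0+\tilde\sP'(\varsigma_0-\tilde\varsigma_0).$$
We expand the first term on the right as a telescopic sum, keeping the operators with a tilde on the left. Every term then has norm at most $C\delta^{-1/2}d$, and \eqref{small} follows.
\end{proof}

Let $(\cF_t)$ be an increasing family of invariant subalgebras containing $B$. Suppose that $\cF_t$ contains the increments of $S$ before $t$ and is free from those after $t$. We call \emph{solution} a family of extensions $\xi(t)$ over $\cF_t$ such that, uniformly in $t$ as $\tau\to0^+$,
\begin{equation}\label{sol}
E_{\cF_t}\xi(t+\tau)=e^{-\beta\tau/2}\xi(t),\qquad\big\|\xi(t+\tau)-\xi(t)-\varsigma_{\xi(t)}\big(S(t+\tau)-S(t)\big)\big\|_2=o(\sqrt\tau).
\end{equation}
Here $\varsigma_\xi$ is extended by homogeneity to the real multiples of a circular column. Consider two solutions for the same filtration and the same $S$, over possibly different frames. By Pythagoras' theorem, $d_e(t+\tau)^2=e^{-\beta\tau}d_e(t)^2+\tau\|\varsigma-\tilde\varsigma\|_2^2+o(\tau)$. So Lemma \ref{lip} gives
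\begin{equation}\label{contr}
d_e(t)^2\leq e^{-(t-t_0)/(4N)}d_e(t_0)^2+C\varepsilon_e^2\qquad(t\geq t_0).
\end{equation}
In particular, a solution is determined by its initial value.

\begin{lemma}\label{exist}
Every extension $\xi^0$ over $\cF_{t_0}$ is the initial value of a solution. This solution lies in the algebra generated by $B$, $\xi^0$ and the increments of $S$ after $t_0$.
\end{lemma}

\begin{proof}
By Proposition \ref{angle}, $1-\sP'\sP\sP'$ is invertible in $M_N(\cB)$. So \eqref{sigma} makes sense for every column $\xi$ of type $e$ which is close to $\xi^0$ in operator norm, and $\varsigma_\xi$ is a real analytic function of $\xi$ for this norm. The Neumann series converges uniformly on a complex neighbourhood of $\xi^0$.

We use the free stochastic integral and the It\^o product formula of \cite{bs98}. They are obtained from Riemann sums as in the scalar case: for an adapted step integrand, \eqref{khin} and the orthogonality of the increments give $\|\int\zeta_t(dS)\|\leq2(\int\|\zeta_t\|^2dt)^{1/2}$. After a change of origin and of scale in time, we have to solve
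$$\xi(t)=\xi^0+\lambda\int_0^t\varsigma_{\xi(r)}(dS(r))-\frac{\lambda^2\beta}2\int_0^t\xi(r)\,dr,\qquad0\leq t\leq1,$$
for some small real $\lambda$. We apply the implicit function theorem in the space of norm continuous adapted paths of columns of type $e$. It gives a solution which is a convergent power series in $\lambda$.

It remains to check \eqref{rel}. These relations hold at $\lambda=0$. Suppose that they hold modulo $\lambda^k$ for all $t$. Then $\sP$ and $\sP'$ are idempotent modulo $\lambda^k$, so \eqref{tangent} holds modulo $\lambda^k$. We claim that \eqref{ito} does too. Replace the inverse in \eqref{sigma} by a partial sum of its Neumann series. Then $E_A(\varsigma^*\varsigma)$ is an invariant polynomial in the entries of the columns, and its coefficients are polynomials in their moments. The proof of Lemma \ref{rigid} evaluates both the moments and this polynomial by using only covariance and finitely many applications of \eqref{rel}. So its value is congruent modulo $\lambda^k$ to the value for a true frame. The same holds for $\varsigma^\flat$. The Taylor coefficients converge as the partial sums tend to the inverse, which proves the claim.

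Now the It\^o formula gives
$$d(\xi^*\xi)=\lambda(\xi^*\varsigma+\varsigma^*\xi)(dS)+\lambda^2\big(E_A(\varsigma^*\varsigma)-\beta\xi^*\xi\big)dt\equiv0\mod\lambda^{k+1}.$$
The same computation applies to $\xi^{\flat*}\xi^\flat$, to $\xi_f^*\xi$ for $f\in I_a$, and to $\xi_f^*\xi^\flat$ for $f\in I_b$. So \eqref{rel} holds to all orders, hence exactly.

We obtain a solution on a short interval. By Lemma \ref{rigid}, the length of this interval and the distribution of the solution do not depend on $\xi^0$. So we can iterate, and \eqref{sol} holds uniformly.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step1}]
\emph{The stationary solution.} Enlarge $B$ by an extension $\xi^0$, keeping $S$ free from the result. Consider the solution started from $\xi^0$ at time $t_0$. By \eqref{contr}, it converges as $t_0\to-\infty$ to a stationary solution $(\xi(t))_{t\leq0}$, which does not depend on $\xi^0$.

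From now on, $\cF_t$ is the algebra generated by $B$ and the increments of $S$ before $t$. Take two extensions $\xi^0,\xi^1$ which are free over $B$. The algebras $W^*(\cF_t,\xi^0)$ and $W^*(\cF_t,\xi^1)$ are free over $\cF_t$, and both contain the entries of $\xi(t)$. So $\xi(t)$ is a column over $\cF_t$. We put
$$\xi_e=\xi(0),\qquad S'(t)=S(t)+\gamma\int_t^0\xi(r)\,dr.$$
By uniqueness, these depend only on $S$ and on the columns at $a$ and $b$. The two estimates of the proposition follow from \eqref{contr}.

\emph{Reversed martingales.} Let $B_t=W^*(B,\xi(t))$, and let $\cG_t$ be generated by $B_t$ and the increments of $S$ after $t$. By Lemma \ref{exist}, $\cG_t$ contains $\xi(r)$ and $S'(r)$ for $r\geq t$. By freeness, $E_{\cG_t}$ coincides with $E_{B_t}$ on $\cF_t$. By Lemma \ref{rigid}, it follows that $E_{\cG_t}\zeta=\langle\xi(t),\zeta\rangle\xi(t)$ for every column $\zeta$ of type $e$ over $\cF_t$. For $r<t$, we deduce from \eqref{sol} that
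$$\langle\xi(t),\xi(r)\rangle=e^{-\beta(t-r)/2},\qquad\langle\xi(t),S(t)-S(r)\rangle=\gamma\int_r^te^{-\beta(t-r')/2}dr'.$$
Hence
\begin{equation}\label{rev}
E_{\cG_t}\xi(r)=e^{-\beta(t-r)/2}\xi(t),\qquad E_{\cG_t}\big(S'(r)-S'(t)\big)=0.
\end{equation}

\emph{The column $S'$ is Brownian and free from $B_0$.} This is a version of the free L\'evy theorem of \cite{bcg03}, and we prove it by replacement. Let $S''$ be a Brownian column free from everything. Put $Y^t(r)=S'(r\vee t)+S''(r)-S''(r\vee t)$, where $\vee$ denotes the maximum. Fix a monomial in the entries of $\xi_I$, of $\xi(0)$, of finitely many $Y^t(r_k)$, and their adjoints. We show that its expectation does not depend on $t$.

Take an interval $[t-\tau,t]$ with no $r_k$ in its interior. Let $\Delta,\Delta',\Delta''$ be the increments of $S,S',S''$ from $t$ to $t-\tau$. The monomials at times $t-\tau$ and $t$ are obtained by substituting $\Delta'$ and $\Delta''$ respectively in the same polynomial. Its coefficients are bounded eigenoperators, built from $\cG_t$ and from the increments of $S''$ before $t-\tau$. The terms of degree $0$ agree. Those of degree $1$ have zero expectation, by \eqref{rev} and freeness. Those of degree at least $3$ are $O(\tau^{3/2})$.

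In the terms of degree $2$, replace $\Delta'$ by $\Delta$, from which it differs by $O(\tau)$. In their coefficients, replace $(\xi(r))_{r\geq t}$ by the solution started at time $t$ from $\xi(t-\tau)$. By \eqref{contr}, this changes the coefficients by $O(\sqrt\tau)$ in $L^2$. The new coefficients have the same joint distribution as the old ones, and they are free from $\Delta$. So the terms of degree $2$ agree up to $O(\tau^{3/2})$. Summing over a fine subdivision, we see that the expectation is constant, as required.

By stationarity, the increments of $S'$ before $t$ are free from $B_t$. Since they lie in $\cF_t$, they are also free from $\cG_t$.

\emph{Generation.} With the notation above, $\xi(t-\tau)-\xi(t)=\varsigma_{\xi(t-\tau)}(\Delta)+o(\sqrt\tau)$. We compare this with $\varsigma_{\xi(t)}(\Delta')$. In both expressions the increment is free from the frame. So truncating the Neumann series changes each of them by an arbitrarily small multiple of $\sqrt\tau$. The truncated expressions are polynomials, and they differ by $O(\tau)$ in $L^2$. Thus
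$$\|\xi(t-\tau)-\xi(t)-\varsigma_{\xi(t)}(\Delta')\|_2=o(\sqrt\tau).$$
Together with \eqref{rev}, this says that $\xi$, read backwards in time, is a solution for $S'$ and the filtration $(\cG_t)$. By uniqueness and Lemma \ref{exist}, every $\xi(t)$ is a column over $W^*(B_0,S')$. Then so is every $S(t)$.
\end{proof}

\section{The last column at a vertex}

We now assume that $I_a$ consists of all the edges with source $a$ other than $e$, that $I_b=\emptyset$, and that $\mu\geq\delta/N$. The range of the new column is then prescribed, and \eqref{room} fails.

\begin{prop}\label{step2}
Let $c_f$, $f\in I_a\cup\{e\}$, be circular columns of type $f$, free from each other and from $B$. There are invariant elements $y_f\in p_{t(f)}W^*(c)p_b$, for $f\in I_a$, and $k=k^*\in p_bW^*(c)p_b$, which do not depend on the frame, and a canonical extension $\xi_e$, with the following properties.
\begin{enumerate}
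\item The entries of the $c_f$ for $f\in I_a$, the $y_f$ and $k$ form a Gaussian family which is free from $W^*(B,\xi_e)$.
\item This family and $W^*(B,\xi_e)$ generate $W^*(B,c)$.
\item The column $\xi_e$ depends only on $c$ and on the $\xi_f$, $f\in I_a$. If $c$ is free from $W^*(\xi_I,\tilde\xi_I)$, then $\|\xi_e-\tilde\xi_e\|_2\leq C\varepsilon_e$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\eta=\sum_{f\in I_a}\xi_f$, $c'=\sum_{f\in I_a}c_f$ and $\pi=\sum_{f\in I_a}p_{t(f)}$. Enlarge $B$ by an auxiliary extension $\xi^0$, keeping $c$ free from the result. The projection $\eta\eta^*+\xi^0\xi^{0*}$ has trace $\delta$, so it is the identity. A computation of covariances shows that $x=(\eta+\xi^0)^*(c'+c_e)$ is a standard circular element, free from the $p_{t(f)}$, in the corner $\pi+p_b$ of the invariant algebra. In this corner $p_{t(f)}$ has normalized trace $\mu(f)/\delta$, so $\pi$ has trace $1-\mu/\delta<1$. Hence $c'^*c'=\pi x^*x\pi$ is invertible under $\pi$, and $r=c'(c'^*c')^{-1/2}$ satisfies $r^*r=\pi$.

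We use Voiculescu's polar decomposition of a circular element \cite{vdn92}. The polar part of $\pi x\pi$ is a Haar unitary, free from the algebra generated by $|\pi x\pi|$ and $\pi x^*p_bx\pi$. So $z=\eta^*r=\pi x\pi(\pi x^*x\pi)^{-1/2}$ is an $R$-diagonal contraction under $\pi$. Its squared $L^2$-norm there is $1-\mu/\delta\leq1-1/N$. By \cite{hl00}, an $R$-diagonal element satisfies $\|z^n\|\leq(n+1)\|z\|\,\|z\|_2^{n-1}$. Therefore $\|(\pi+z)^{-1}\|\leq C$.

Define the Householder matrix
$$U=1-(\eta+r)(\pi+z)^{-1}(\eta+r)^*.$$
Since $(\eta+r)^*(\eta+r)=(\pi+z)+(\pi+z)^*$, this is a unitary covariant matrix at $a$, and $Ur=-\eta$. Let $(1-rr^*)c_e=r_ek_0$ be the polar decomposition, and put
$$\xi_e=Ur_e,\qquad y_f=p_{t(f)}r^*c_e.$$

The column $Uc_e$ has the same covariances as $c_e$ over $W^*(B,\xi^0,c')$. So it is circular and free from this algebra. It follows that the elements $y_f=-\xi_f^*Uc_e$ and $y_0=\xi^{0*}Uc_e$ form a Gaussian family which is free from $W^*(B,\xi^0,c')$. The element $y_0$ is circular under $p_b$ and has modulus $k_0$. Hence $y_0=gk_0$, where $g$ is a Haar unitary under $p_b$ which is free from $k_0$, and $\xi_e=\xi^0g$.

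Since $I_b=\emptyset$, the column $\xi^0g$ is an extension. The algebras generated by $(B,\xi^0)$, $g$, $c'$, $(y_f)$ and $k_0$ are free. We obtain (1) by taking for $k$ the semicircular element which is an increasing function of $k_0$. Statement (2) holds because $U$ is a function of $\eta$ and $c'$, and $Uc_e=\xi_ek_0-\sum_f\xi_fy_f$.

For (3), we use the resolvent identity and the fact that $\phi$ is tracial on invariant elements. They give
$$\tr\big(|U-\tilde U|^2\big)\leq C\,\tr\big((\eta-\tilde\eta)(\eta-\tilde\eta)^*\big)=C\sum_{f\in I_a}\mu(f)d_f^2.$$
By \eqref{kms}, $\mu\|(U-\tilde U)r_e\|_2^2\leq\tr(|U-\tilde U|^2)$. Since $\mu\geq\delta/N$, this proves (3).
\end{proof}

\section{Free complementation}

In the next statement, eigenvalues are computed for the uniform state on $\C^2$.

\begin{theorem}\label{compl}
There is a constant $\delta_N>N$ with the following property. If $\delta\geq\delta_N$, then
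$$\cT\cong\cL*_{\C^2}\cT'$$
over $\C^2$, where $\cT$ and $\cT'$ are generated by countable Gaussian families over $\C^2$ of the following form.
\begin{enumerate}
\item In both families, the generators in $1_0(\cdot)1_1$ have eigenvalues of the form $q_iq_j$, and these generate $\Lambda$. The other generators lie in the diagonal corners and have eigenvalues in $\Lambda_0$.
\item The family for $\cT$ strictly contains a set of $N^2$ off-diagonal generators with eigenvalues $q_iq_j$, $1\leq i,j\leq N$.
\item The family for $\cT'$ contains a semicircular element under $1_1$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The order on the edges.} Choose rationally independent real numbers $\ell_j$ so close to the $\log q_j$ that all strict inequalities among $0,\log q_1,\dots,\log q_N$ are preserved. Put $\ell(a)=\sum_ja_j\ell_j$. An edge $e$ from $a$ to $b$ is \emph{ascending} if $\ell(a)<\ell(b)$. Ascending edges have weight at least $1$, and the others have weight at most $1$. We order the ascending edges lexicographically by $(\ell(a),\ell(b))$, and we call $\ell(a)$ the \emph{level} of $e$ and of $\bar e$.

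The \emph{predecessors} of an ascending edge $e$ are the edges $f$ with source $a$ and $\ell(t(f))<\ell(b)$, and those with source $b$ and $\ell(t(f))<\ell(a)$. Up to orientation, they are exactly the earlier edges which meet $e$. There are constants $0<\nu<\nu'$ such that each predecessor is either an ascending edge with source $a$, or has its level in $[\ell(a)-\nu',\ell(a)-\nu]$. So an edge has only finitely many iterated predecessors above any given level.

Among the edges with source $a$, the weight is a non-decreasing function of $\ell(t(f))$. We call the last of them \emph{maximal}. It has weight at least $\delta/N>1$, so it is ascending. If $e$ is maximal at $a$, then $a$ is the lowest neighbour of $b$, so $e$ has no predecessor at $b$. Thus Proposition \ref{step2} applies to $e$ and to any frame on a set of earlier edges which contains its predecessors. If $e$ is ascending and not maximal, then \eqref{room} holds for such a frame. Indeed, the maximal edge at $a$ is still missing, and $\bar e$ and the predecessors at $b$ have weight at most $1$. So Proposition \ref{step1} applies.

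\emph{The noise.} Attach to each ascending edge $e$ the noise $Z_e$ required by the relevant proposition, these families being mutually free. The group $\{a\in\Z^N:|a|=0\}$ acts by translation. Let $\cT$ be generated over $\C^2$ by one copy of $Z_e$ for each translation class, with the same covariances. We grade it by giving the degree $t(f)-s(f)$ to the entries of a column of type $f$. In a noncrossing pairing, the product enclosed by a pair has degree $0$. So the Wick formula shows that the $Z_e$ generate $\widehat\cT$.

\emph{The recursion.} For $L\in\R$ we define a frame $\xi^L$ on all the edges, in $\widehat\cL*_D\widehat\cT$. On the edges of level at most $L$ it is the canonical frame. On the other edges it is given recursively by Propositions \ref{step1} and \ref{step2}, which also produce new Gaussian families $Z_e'^L$. By induction on finite sets closed under taking predecessors above the level $L$, the families $Z_e'^L$ are free from each other and from $W^*(\xi^L)$.

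Compare two frames which satisfy the recursion above the level $L$, and whose columns before any such edge $e$ are jointly free from $Z_e$. Both propositions give $d_e\leq C\varepsilon_e$. In \eqref{eps}, only the ascending edges with source $a$ can have a coefficient larger than $2\delta^{-1/2}$. An induction over these edges, of which there are at most $N$, gives
$$d_e\leq C\delta^{-1/2}\sup\{d_f:\ f\text{ has level in }[\ell(a)-\nu',\ell(a)-\nu]\}.$$
We take $\delta_N$ so large that $C\delta^{-1/2}\leq\frac12$. Since $d_f\leq2$, we get $d_e\leq2^{1-n}$ whenever $\ell(a)>L+n\nu'$.

So $\xi^L_e$ converges, as $L\to-\infty$, to a column $\xi_e$, and the limit is a frame $\xi$. It does not depend on the initial frame. By using two free copies of $\widehat\cL$, we see that $\xi_e$ lies in the algebra generated by the $Z_f$ with $f\leq e$. By the estimates in the two propositions, $\xi$ satisfies the recursion at every edge, and $Z_e'^L$ converges to the corresponding family $Z_e'$. All these convergences hold in $L^2$ for bounded eigenoperators, so the moments converge. Hence the $Z_e'$ are free from each other and from $W^*(\xi)$. Each $Z_e$ lies in $W^*(\xi,Z_e')$. By Lemma \ref{rigid}, $W^*(\xi)$ is a copy of $\widehat\cL$, and
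$$\widehat\cT=W^*(\xi)*_DW^*(Z_e':e\text{ ascending}).$$

\emph{Descent.} Translation by $a$ sends $\xi^L$ to $\xi^{L+\ell(a)}$, so it preserves the families $\xi$ and $Z'$. Their entries therefore have the form $x\ot\mathrm e_{ab}$, where $x\in\cT$ is homogeneous and depends only on the translation class. The $\C^2$-valued moments of homogeneous elements are the $D$-valued moments of their lifts. Thus $\xi$ descends to a copy of $\cL$, and $Z'$ descends to a Gaussian family which generates an algebra $\cT'$. These two algebras are free over $\C^2$ and generate $\cT$.

A column in the direction $\epsilon_j$ gives, up to adjoints, generators with eigenvalues $q_iq_j$, $1\leq i\leq N$. These already generate $\Lambda$. The elements $y_f$ have eigenvalues $q_i/q_j$. The maximal edges at the even vertices provide the $N^2$ generators in (2) and the element $k$ in (3). Those at the odd vertices provide further generators of $\cT$.
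\end{proof}

\section{The factors $L^\infty(U_Q^+)$ and $L^\infty(\G\wr_*\aut)$}

We can now prove the main results. Recall that $\Lambda$ is generated by the $q_iq_j$ and $\Lambda_0$ by the $q_i/q_j$. Both groups are non-trivial when $\delta>N$.

\begin{theorem}\label{main}
If $\delta\geq\delta_N$, then $(L^\infty(U_Q^+),h)\cong(T_\Lambda,\varphi_\Lambda)$.
\end{theorem}

\begin{proof}
Let $g$ be a Haar unitary free from $M$. The matrix $(g^*u_{ij})$ satisfies the defining relations of $G$ and its distribution is invariant, so it has the same distribution as $u$. Conjugating by $\mathrm{diag}(g,1)$, we identify $M\ot M_2(\C)$ with the subalgebra of $(M*L(\Z))\ot M_2(\C)$ generated by $\cL$ and $z=g\ot\mathrm e_{01}$. In particular,
$$M\ot M_2(\C)=\cL*_{\C^2}M_2(\C).$$

Take the free product over $\C^2$ of both sides of Theorem \ref{compl} with $M_2(\C)$. Multiplying the Gaussian generators by $z$ and $z^*$ moves them under $1_0$. There they form Gaussian families over $\C$ whose eigenvalues generate $\Lambda$. The corner under $1_0$ therefore gives a state preserving isomorphism $T_\Lambda\cong M*T_\Lambda$. It remains to prove that $M\cong M*T_\Lambda$.

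By Remark \ref{diffuse}, there are non-zero projections $p,p'\in M_1^h$ such that $p+p'=1_1$ and $u_{ij}p\neq0$ for all $i,j$. Let $\cA=W^*(\cL,zp)$. The centralizer of $1_0\cA1_0$ contains the diffuse algebra $M_0^h$ and the projection $gpg^*$, which is free from $M$. An element commuting with the former lies in $M$, and if it also commutes with the latter then it is a scalar. So this centralizer is a II$_1$ factor. The corner $1_0\cA1_0$ contains the non-zero elements $u_{ij}pg^*$, so its group of eigenvalues is $\Lambda$. By Lemma \ref{centr}, the centralizer of $\cA$ is a II$_1$ factor. It therefore contains a partial isometry $w$ with the same source and range as $zp'$.

Let $g'$ be a Haar unitary under $p'$, free from everything over the span of $1_0,p,p'$. The unitary $g(p+g')$ is again a Haar unitary free from $M$. So the pair $(\cA,zp')$ has the same distribution as $(\cA,zp'g')$. It follows that $w^*zp'$ is a Haar unitary under $p'$ which is free from $\cA$ over this span. Thus $M\ot M_2(\C)$ is obtained from $\cA$ by adjoining one semicircular element under $p'$. Lemma \ref{gauss} gives $M\cong1_0\cA1_0*T_\Lambda$, and hence $M\cong M*T_\Lambda$.
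\end{proof}

\begin{theorem}\label{wreath}
Let $\delta\geq\delta_N$ and $\psi=\delta^{-1}\Tr(Q\,\cdot\,)$. Then
$$L^\infty(\aut)*L(\Z)\cong T_{\Lambda_0}.$$
Moreover, $L^\infty(\G\wr_*\aut)\cong T_{\Lambda_0}$ whenever $\G$ is an infinite compact metrizable group or the dual of $\mathbb F_n$, $1\leq n\leq\infty$.
\end{theorem}

\begin{proof}
We first show that $M_1*L(\Z)$ absorbs $T_{\Lambda_0}$. Let $k$ be a semicircular generator of $L(\Z)$, and let $p\in M_1^h$ be a projection with $h(p)=1/2$. Put $\cA_1=W^*(M_1,pkp,pk(1-p))$. The corner $p\cA_1p$ is the free product of $W^*(pkp)$ and of an algebra with diffuse centralizer, so its centralizer is a II$_1$ factor. The polar part of $pk(1-p)$ connects $p$ to $1-p$. Hence the centralizer of $\cA_1$ is a factor. We adjoin $(1-p)k(1-p)$ and apply Lemma \ref{gauss}. This gives $M_1*L(\Z)\cong\cA_1*T_{\Lambda_0}$. Consequently, for $1\leq n\leq\infty$,
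\begin{equation}\label{abs}
M_1*L(\mathbb F_n)\cong M_1*L(\Z)\cong M_1*L(\Z)*T_{\Lambda_0}.
\end{equation}

Now give $\C^2$ the state for which $u_{11}\ot\mathrm e_{01}$ lies in the centralizer. All the eigenvalues of $\cL$, $\cT$ and $\cT'$ then belong to $\Lambda_0$. Let $\cA_2\subset\cT$ be generated by $\cL$ and the semicircular element of Theorem \ref{compl}(3). Then $1_1\cA_21_1=M_1*L(\Z)$, and the centralizer of $\cA_2$ is a factor by Lemma \ref{centr}. By Lemma \ref{gauss} and \eqref{abs}, $1_1\cT1_1\cong M_1*L(\Z)$.

On the other hand, the $N^2$ generators of Theorem \ref{compl}(2) generate the free graph algebra of a weighted graph with two vertices. By \cite{hn20}, the algebra of a finite connected weighted graph is $(T_\Gamma,\varphi_\Gamma)$, provided that the group $\Gamma$ generated by the weights of the loops is non-trivial and that the weights at each vertex add up to at least $1$. Here $\Gamma=\Lambda_0$ and both sums are $\delta^2$. Adjoining the other generators, Lemma \ref{gauss} gives $\cT\cong T_{\Lambda_0}$. This is a type III factor, so $M_1*L(\Z)\cong T_{\Lambda_0}$. Exchanging $Q$ and $Q^{-1}$ gives the first assertion.

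For the second one, consider the representations $u\ot\kappa\ot v$ of the free product of $G$ and $\G$, where $\kappa$ runs over the irreducible representations of $\G$. They satisfy the defining relations of $\G\wr_*\aut$ \cite[Definition 2.6]{fp16}. By \cite[Theorem 3.5]{fp16} and the count of diagrams in the proof of \cite[Theorem 4.1]{fp16}, their tensor products have no more fixed vectors than those of the basic representations of the free wreath product. So the Haar states correspond, and $L^\infty(\G\wr_*\aut)$ is the subalgebra of $M*L^\infty(\G)$ generated by the elements $u_{ij}xu_{kl}^*$, $x\in L^\infty(\G)$.

This subalgebra is the corner under $1_0$ of $\cL*_{\C^2}(\C\oplus L^\infty(\G))$. The projection $1_1$ has central support $1$, and its corner is $M_1*L^\infty(\G)$. In the cases considered, $L^\infty(\G)$ with its Haar state is $L(\mathbb F_n)$ for some $1\leq n\leq\infty$. By \eqref{abs}, this second corner is the type III factor $T_{\Lambda_0}$. The two corners are therefore isomorphic.
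\end{proof}

\begin{remark}
By the classification of \cite{shl97}, the group $\Lambda$ is a complete isomorphism invariant of the factors in Theorem \ref{main}, and $\Lambda_0$ is one for the factors in Theorem \ref{wreath}. In particular, these factors remember neither the size $N$ nor the quantum dimension.
\end{remark}

\end{document}
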